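\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\JJ}{\mathbb J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\hT}{\widehat T}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\jac}{jac}
\DeclareMathOperator{\Diff}{Diff}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conv}{Convention}
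\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The number of equations of the locus of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to an additive constant, how many Siegel modular forms are needed to cut out the locus of Jacobians set-theoretically in the Satake compactification of $\cA_g$. For $g\ge44$ and at any level, this number lies between $\dim\cA_g-22$ and $\dim\cA_g+1$, whereas the codimension is $\dim\cA_g-3g+3$. The obstruction comes from the locus of products of elliptic curves, and from the elliptic cusp form of weight $12$.

We also show that for $g\ge6$, in any neighborhood of a diagonal period matrix, the number of holomorphic functions needed to define the locus of Jacobians exceeds its codimension by at least $g-4$.
\end{abstract}

\maketitle

\section*{Introduction}
In its classical form, the Schottky problem asks for modular forms whose common zero locus is the closure of the locus of Jacobians. In genus $4$ one form suffices, by the work of Schottky and Igusa \cite{igusa}. In higher genus a basic question is how many equations a solution must have.

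If one only requires the Jacobians to form an irreducible component of the zero locus, the answer is the codimension $(g-2)(g-3)/2$, and Farkas, Grushevsky and Salvati Manni \cite{fgsm} gave that many explicit equations. Much less is known when extra components are not allowed. Intersection-theoretic computations of Faber \cite{faber} and Grushevsky (see \cite{survey}) show that the locus of Jacobians is not a complete intersection for $g=5,6,7$. We know of no earlier lower bound whose excess over the codimension grows with $g$.

Here we show that the locus of Jacobians needs almost as many equations as any subvariety can need. As in the work of Bruns and Schw\"anzl \cite{bs} on determinantal varieties, the obstruction is the cohomology of the complement. We produce it by comparing the Jacobians of all genera with the cobordism category of surfaces. The two agree in every genus $h\ge2$. They differ along the products of elliptic curves, because a curve of genus one has translations which its Jacobian does not see.

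\smallskip
We work over $\mathbb C$. Let $\HH_g$ be the Siegel space, $\cA_g$ the coarse moduli space of principally polarized abelian varieties (ppav), and $\cA_g^*$ its Satake compactification. Put
$$N:=\dim\cA_g=g(g+1)/2.$$
Let $\cJ_g\subset\cA_g$ and $\cJ_g^*\subset\cA_g^*$ be the closures of the locus of Jacobians, and let $\JJ_g\subset\HH_g$ be the preimage of $\cJ_g$. For a subgroup $\Gamma\subset\Sp(2g,\ZZ)$ of finite index, the \emph{Schottky ideal} is the homogeneous ideal generated by the modular forms for $\Gamma$ that vanish on $\JJ_g$. Its zero locus in the Satake compactification $\cA_\Gamma^*$ of $\Gamma\backslash\HH_g$ is the preimage $\cJ_\Gamma^*$ of $\cJ_g^*$. We write $r(\Gamma)$ for the least number of modular forms with common zero locus $\cJ_\Gamma^*$, that is, the least number of forms generating the Schottky ideal up to radical.

\begin{thm}\label{thm:main}
For every $g\ge44$ and every subgroup $\Gamma\subset\Sp(2g,\ZZ)$ of finite index,
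$$\frac{g(g+1)}2-22\ \le\ r(\Gamma)\ \le\ \frac{g(g+1)}2+1.$$
More strongly, $\cA_\Gamma^*\setminus\cJ_\Gamma^*$ is not a union of fewer than $N-22$ affine open sets.
\end{thm}

\begin{rem}
The upper bound is Kronecker's, and holds for every closed subvariety. The lower bound exceeds the codimension by $3g-25$. It applies in particular to systems of homogeneous polynomials in theta constants, since a power of such a polynomial is a modular form. We do not determine the exact value of $r(\Gamma)$.
\end{rem}

Theorem \ref{thm:main} concerns equations that have the correct zero locus also on the boundary. Our second bound is smaller, but it involves neither the boundary nor modularity.

\begin{thm}\label{thm:local}
Let $g\ge6$, and suppose that in a neighborhood of some diagonal period matrix $\JJ_g$ is the common zero locus of $r$ holomorphic functions. Then
$$r\ \ge\ N-2g-1\ =\ \frac{(g-2)(g-3)}2+(g-4).$$
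\end{thm}

In particular, at least $N-2g-1$ modular forms are needed to define $\cJ_g$ inside $\cA_g$. For $g=6$ the proof reduces to Hartshorne's connectedness argument \cite{hartshorne}, applied to two branches of $\JJ_6$.

\begin{rem}\label{rem:credit}
The proof of Theorem \ref{thm:main} builds on two earlier pieces of work. One is the computation of the stable cohomology of $\cA_g^*$ by Charney and Lee \cite{charneylee}, in the form given by Chen and Looijenga \cite{cl}, whose spectral sequence we use. The other is the genus filtration of the cobordism category of surfaces. This filtration, and the description of its graded pieces by curve complexes, are due to Barkan and Steinebrunner; see \cite[\S5.5]{steinebrunner}. We also need a filtered map to the locus of Jacobians, so we derive the graded pieces in a model where this map can be written down.
\end{rem}

Section \ref{sec:notation} fixes notation and collects the facts about $\cA_g^*$ that we use. In Section \ref{sec:local} we prove Theorem \ref{thm:local}. Section \ref{sec:cob} introduces a chain complex of connected cobordisms, and Section \ref{sec:compare} compares it with the locus of Jacobians. Theorem \ref{thm:main} is deduced in Section \ref{sec:satake}.

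\section{Notation: Satake compactifications and chains}\label{sec:notation}
All homology and cohomology is rational. We have $\cA_g^*=\bigsqcup_{m\le g}\cA_m$. The Torelli map extends to a morphism $\jac\colon\overline{\cM}_g\to\cA_g^*$, which sends a stable curve to the Jacobian of its normalization \cite{namikawa}. Hence $\cJ_g^*=\bigsqcup_{m\le g}\cJ_m$, and $\cJ_m$ consists of the products of Jacobians of total dimension $m$. We set
$$\cU_g:=\cA_g^*\setminus\cJ_g^*,$$
which is empty for $g\le3$.

The product of ppav makes $\cA_\infty^*=\bigcup\cA_g^*$ and $\cJ_\infty^*=\bigcup\cJ_g^*$ into connected commutative topological monoids. We put $\cM_1:=\cA_1$, identify the topological space $\cM_h$ with its image in $\cJ_h^*$, and write $\partial_h:=\cJ_h^*\setminus\cM_h$. A ppav is uniquely a product of indecomposable ones, so $\cJ_\infty^*$ is, as an abstract commutative monoid, free on $\bigsqcup_{h\ge1}\cM_h$.

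Let $j\colon\cA_g\to\cA_g^*$ be the inclusion. Since $\cA_g^*$ is normal, $R^0j_*\QQ=\QQ$.

\begin{prop}[{\cite{charneylee}, \cite[Theorem 1.2, \S2, Corollary 2.3]{cl}}]\label{prop:cl}
\
\begin{enumerate}
\item[(a)] The ring $H^*(\cA_\infty^*)$ is a polynomial ring, with one generator in degree $2$ and two generators in each degree $6,10,14,\dots$
\item[(b)] The restriction of $R^qj_*\QQ$ to a stratum $\cA_m$ is the sheaf defined by a representation of $\Sp(2m,\ZZ)$.
\item[(c)] If $2q<g-h-1$, the restriction of $R^qj_*\QQ$ to $\cA_h^*$ is constant.
\end{enumerate}
\end{prop}

\begin{lm}\label{lm:stable}
Let $X_g$ be one of $\cA_g^*$, $\cJ_g^*$, $\cU_g$, and let $\cF=R^qj_*\QQ$ with $q\ge0$. Then $H_c^p(X_g,\cF)\to H_c^p(X_h,\cF)$ is an isomorphism for $p<h\le g$.
\end{lm}
\begin{proof}
It suffices to show that $H_c^p(-,\cF)$ vanishes for $p<m$ on $\cA_m$, on $\cJ_m$ and on $\cA_m\setminus\cJ_m$. The third case follows from the first two. The first follows from Poincar\'e duality, since $\Sp(2m,\ZZ)$ has virtual cohomological dimension $m^2$ \cite{borelserre}.

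Stratify $\cJ_m$ by the dimensions $h_1,\dots,h_k$ of the indecomposable factors. By the Torelli theorem, the compactly supported cohomology of $\cF$ on a stratum is the invariant part, for a finite group of signs and permutations, of that of a local system on the orbifold $\prod\cM_{h_i}$. The orbifold fundamental group of $\cM_h$ has virtual cohomological dimension $4h-5$ for $h\ge2$ \cite{harer}, and $1$ for $h=1$. By Poincar\'e duality this cohomology vanishes below degree $\sum(2h_i-1)\ge m$.
\end{proof}

We will check quasi-isomorphisms of chain complexes on stalks, using the following form of singular chains.

\begin{conv}\label{conv}
We write $S_*$ for ordinary rational singular chains. For a sheaf $\cF$ of $\QQ$-vector spaces on a space $Y$, let $C_*(Y;\cF)$ be the direct limit, under iterated barycentric subdivision, of the complex with terms
$$\bigoplus_{s\colon\Delta^q\to Y}\Gamma(\Delta^q,s^{-1}\cF).$$
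As $\Delta^q$ is compact, this functor of $\cF$ is exact and commutes with direct sums. Hence it preserves quasi-isomorphisms of nonnegatively graded chain complexes of sheaves. For a local system it computes the usual homology.

Suppose that $e\colon E\to Y$ is a local homeomorphism, $E$ is Hausdorff, and $L$ is a local system on $E$. Let $e_!L$ be the sheaf with stalks $\bigoplus_{x\in e^{-1}(y)}L_x$. Then $C_*(E;L)=C_*(Y;e_!L)$. Indeed, distinct lifts of a simplex are disjoint, and every section of $e_!L$ over a simplex is a sum of sections over lifts after subdivision.

For chain complexes, $[1]$ raises the homological degree by one.
\end{conv}

\section{The locus of Jacobians near the diagonal}\label{sec:local}
In this section we prove Theorem \ref{thm:local}. Put $n=g-6$, and divide period matrices into blocks of sizes $3,1,\dots,1,3$, indexed by $I=\{0,1,\dots,n+1\}$. The block-diagonal matrices form a submanifold
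$$Z=\HH_3\times\HH_1^n\times\HH_3\subset\JJ_g$$
of dimension $g+6$. Fix $x\in Z$ whose blocks are the period matrices of curves $C_0,\dots,C_{n+1}$, where $C_0$ and $C_{n+1}$ are non-isomorphic plane quartics without nontrivial automorphisms. Such points are dense in $Z$. Let $\ep_i\in\Sp(2g,\ZZ)$ act by $-1$ on the $i$-th factor and by $1$ on the others.

For $\tau\in\HH_g$, let $\pi(\tau)$ be the finest partition of $I$ for which $\tau$ is block-diagonal. The decomposable matrices form a locally finite union of translates of the submanifolds $\HH_a\times\HH_{g-a}$, and the translates through $x$ correspond to the splittings of $I$ into two parts. So for $\tau$ near $x$, the parts of $\pi(\tau)$ correspond to the indecomposable factors of $\tau$.

\begin{lm}\label{lm:sphere}
There are a neighborhood $\Omega$ of $x$ in $\JJ_g$ and a class in $\widetilde H^n(\Omega\setminus Z)$ whose restriction to $\Omega'\setminus Z$ is nonzero for every neighborhood $\Omega'\subset\Omega$ of $x$.
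\end{lm}
\begin{proof}
We first define a sign. Let $\mathcal T$ be the space of stable curves of compact type with a symplectic basis of $H_1$. The period map $\mathcal T\to\JJ_g$ is proper and surjective. A curve over $x$ contains $C_0$ and $C_{n+1}$, and its marking differs from the given one by a sign on each of them. The product $s$ of these two signs is locally constant on the fiber over $x$. By properness it extends to a locally constant function on the preimage of a small neighborhood $\Omega$, which we take invariant under all $\ep_i$. The elements $\ep_0$ and $\ep_{n+1}$ reverse $s$, and the other $\ep_i$ preserve it.

The curves over a point $\tau\in\Omega$ are trees assembled from fixed curves of positive genus and from rational curves. Those with a prescribed marking on each component form a connected set, as one sees inductively by sliding a leaf along the rest of the curve. By the Torelli theorem these sets are permuted transitively by the group generated by the elements $\prod_{i\in b}\ep_i$, $b\in\pi(\tau)$. Thus if $0$ and $n+1$ lie in the same part of $\pi(\tau)$, then $s$ is constant on the fiber. This gives a locally constant function $s(\tau)$ on the open set of such $\tau$.

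Let $\Pi$ be the following finite poset. It contains the partitions of $I$ that separate $0$ from $n+1$, other than the partition into singletons, with coarser partitions being larger. It also contains two incomparable elements $+$ and $-$, larger than all the others. Its order complex has dimension $n$. Define
$$\rho\colon\Omega\setminus Z\to\Pi$$
by $\rho(\tau)=\pi(\tau)$ if $\pi(\tau)$ separates $0$ from $n+1$, and by $\rho(\tau)=s(\tau)$ otherwise. This map is continuous for the topology on $\Pi$ in which the upward closed sets are open. The homology of this finite space is that of the order complex \cite{mccord}.

Next we construct a sphere. Join $C_0,\dots,C_{n+1}$ in a chain, attaching each elliptic curve at two of its $2$-torsion points, and use flat local coordinates at these points. Plumb the node between $C_i$ and $C_{i+1}$ with parameter $t_i$, as in \cite[Chapter III]{fay}. This gives a map from a small polydisc to $\mathcal T$, with period matrices $\phi(t_0,\dots,t_n)$ and $\phi(0)=x$. The involution of the elliptic curve $C_i$ shows that
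\begin{equation}\label{eq:flip}
\ep_i\,\phi(t)=\phi(t_0,\dots,-t_{i-1},-t_i,\dots,t_n)\qquad(1\le i\le n).
\end{equation}
Put $\phi'(t)=\ep_0\,\phi(-t_0,t_1,\dots,t_n)$. If $t_i=0$, then $\ep_0\ep_1\cdots\ep_i$ fixes $\phi(\pm t_0,t_1,\dots,t_n)$, so \eqref{eq:flip} gives $\phi'(t)=\phi(t)$. If no $t_i$ vanishes, the curves are smooth, and $s(\phi'(t))=-s(\phi(t))$.

Therefore $\phi$ and $\phi'$ define a map to $\Omega\setminus Z$ from the sphere $S^n$ obtained by gluing two copies of the simplex $\{t_i\ge0,\ \sum t_i=\delta\}$ along their boundary. Its composition with $\rho$ is independent of the small number $\delta>0$. It is the map from $S^n$ to its poset of cells, which is a weak equivalence, followed by an embedding of this poset in $\Pi$. The embedding is injective on $\widetilde H_n$, because the order complex of $\Pi$ has no simplices of dimension $n+1$. So some class pulled back from $\Pi$ is nonzero on all these spheres, and they shrink to $x$ as $\delta\to0$.
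\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Every neighborhood of a diagonal matrix contains a point $x$ as above, and we work near $x$. Let $i\colon Z\to\JJ_g$ be the inclusion. Lemma \ref{lm:sphere} says that $\mathcal H^{n+1}(i^!\QQ)_x\ne0$.

We use the standard properties of the perverse $t$-structure \cite[Chapter X]{ks}. Restriction to the zero locus of one function lowers perverse degrees by at most one, so $\QQ_{\JJ_g}\in{}^pD^{\ge N-r}$. The functor $i^!$ is left $t$-exact, so $i^!\QQ$ has no cohomology sheaves below degree $N-r-\dim Z$. Thus $g-5\ge N-r-(g+6)$, which is the claim.
\end{proof}

\section{The complex of connected cobordisms}\label{sec:cob}
Let $\ba=(a_0<\dots<a_p)$ be a nonempty finite set of real numbers. Let $B_\ba$ be the space of compact oriented surfaces $W\subset[a_0,a_p]\times\RR^\infty$ such that every $a_i$ is a regular value of the height function $f\colon W\to[a_0,a_p]$, and $\partial W=f^{-1}\{a_0,a_p\}$. For $p=0$ we take closed oriented $1$-manifolds instead. Let $D_\ba\subset B_\ba$ be the subspace of nonempty connected manifolds. The components of $f^{-1}(\ba)$ will be called the \emph{cutting circles} of $W$.

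For $\bb=(b_0<\dots<b_q)\subset\ba$, intersecting with $[b_0,b_q]\times\RR^\infty$ gives a map $B_\ba\to B_\bb$. Taking the sum of the components of the intersection gives a chain map $C_*(D_\ba;\QQ)\to C_*(D_\bb;\QQ)$. We form the total complex
$$K:=\bigoplus_{p\ge0}\ \bigoplus_{a_0<\dots<a_p}C_*(D_\ba;\QQ)[p],$$
using the alternating sum of the maps that omit one $a_i$.

\begin{prop}\label{prop:K}
For $n\ge0$, the space $H_{n+1}(K)$ has dimension one if $n$ is even, and is zero if $n$ is odd.
\end{prop}
\begin{proof}
The nerve of the oriented cobordism category of surfaces is a simplicial $E_\infty$-monoid under disjoint union \cite{cs}. Its realization is connected, and is weakly equivalent to $\Omega^{\infty-1}MTSO(2)$ by the theorem of Galatius, Madsen, Tillmann and Weiss \cite{gmtw}. By the Thom isomorphism, its rational homotopy group in degree $n+1$ is $H_{n+2}(\mathbb{CP}^\infty)$.

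The diagram $\ba\mapsto B_\ba$ is equivalent to the pullback of this nerve along the functor $\ba\mapsto[p]$. This pullback does not change homotopy colimits. Indeed, for each $k$ the pairs consisting of $\ba$ and a monotone map $\ba\to[k]$ are the simplices of a simplicial complex. This complex is contractible, since any finite subcomplex is coned off by the vertex $a\mapsto k$ for large $a$.

Every manifold is the disjoint union of its components, so $B_\ba$ is the free $E_\infty$-monoid on $D_\ba$, and its associated spectrum is $\Sigma^\infty_+D_\ba$. Sending a manifold to the sum of its components identifies the rationalization of this diagram of spectra with $\ba\mapsto C_*(D_\ba;\QQ)$. The associated spectrum commutes with homotopy colimits. Hence $H_*(K)$ is the rational homotopy of the realization of the nerve.
\end{proof}

Let $F_hK\subset K$ be the subcomplex given by the manifolds of genus at most $h$, where a circle has genus $0$. We describe $\gr_hK=F_hK/F_{h-1}K$ by a complex of sheaves.

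Let $\Sigma$ be a closed oriented surface of genus $h$, and put $G=\Diff^+(\Sigma)$. Let $Y$ be the space of pairs consisting of an oriented surface in $\RR^\infty$ diffeomorphic to $\Sigma$ and a smooth real function $f$ on it. It is a bundle over $BG$ with contractible fiber $C^\infty(\Sigma)$. Let $E_\ba\to Y$ parametrize the components $W$ of $f^{-1}[a_0,a_p]$ that have genus $h$ and contain no critical point of $f$ with value in $\ba$. Such a component persists under small changes of $f$, so $E_\ba$ is a Hausdorff space locally homeomorphic to $Y$.

The graph of $f|_W$ defines a map from $E_\ba$ to the genus $h$ part of $D_\ba$, and this map is a weak equivalence. Indeed, the complement of $W$ in the closed surface is a union of discs. The choice of these discs is contractible by Smale's theorem, the choice of an extension of $f$ over them is convex, and the spaces of embeddings in $\RR^\infty$ are contractible.

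Let $\cK$ be the complex of sheaves on $Y$ whose stalk $\cK_f$ has as a basis the pairs $(\ba,W)$ as above, in degree $p$. The face that omits $a_i$ sends $W$ to the sum of the genus $h$ components of its restriction. By Convention \ref{conv} we obtain a quasi-isomorphism
\begin{equation}\label{eq:gr}
C_*(Y;\cK)\longrightarrow\gr_hK.
\end{equation}

A \emph{regular circle} of $f$ is a component of a level set along which $df\ne0$. Distinct regular circles are disjoint. So the isotopy classes of the essential ones form a multicurve $\sigma(f)$, possibly empty.

\begin{lm}\label{lm:stalk}
If $\sigma(f)\ne\emptyset$, then $\cK_f$ is acyclic. If $\sigma(f)=\emptyset$, then its homology is $\QQ$ in degree $1$, generated by $((a_0,a_1),\Sigma)$ for any $a_0<\min f$ and $a_1>\max f$.
\end{lm}
\begin{proof}
We may restrict to the subcomplex where $\ba$ consists of regular values of $f$. To see this, take finitely many generators. For each value $a$ occurring in them, Sard's theorem gives a regular value $a'>a$ so close to $a$ that their cutting circles at level $a$ flow up to level $a'$ without meeting a critical point. The prism operator
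$$(a_0,\dots,a_p)\mapsto\sum(-1)^i(a_0,\dots,a_i,a_i',\dots,a_p'),$$
with collars added to or removed from $W$, is a homotopy that moves these generators and their faces into the subcomplex. On generators of the subcomplex it stays in the subcomplex.

Now fix a finite set $\bb$ of regular values such that $\min\bb<f<\max\bb$ and every class in $\sigma(f)$ occurs in $f^{-1}(\bb)$. It suffices to prove the statement for the subcomplex where $\ba\subset\bb$, and to pass to the limit over $\bb$. The singletons and the consecutive pairs of $\bb$ span a smaller subcomplex. The quotient by it is acyclic: filter it by the interval $[a_0,a_p]$, and the graded pieces are sums of shifted augmented chain complexes of nonempty simplices.

For $h=0$, the remaining two-term complex is the cellular cochain complex of the tree dual to the circles $f^{-1}(\bb)$, with the vertices in degree $1$. For $h\ge1$, it is spanned by the genus $h$ pieces of the surface cut along $f^{-1}(\bb)$. There is one such piece if all these circles bound discs, and none otherwise. In both cases the statement follows.
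\end{proof}

A sphere has no essential circles, and $\Diff^+(S^2)\simeq SO(3)$. So \eqref{eq:gr} and Lemma \ref{lm:stalk} give
\begin{equation}\label{eq:zero}
H_{n+1}(F_0K)\cong H_n(BSO(3)),
\end{equation}
which for $n\ge0$ is $\QQ$ if $4\mid n$, and zero otherwise. In positive genus we will need one more fact.

\begin{lm}\label{lm:V}
For every nonempty multicurve $\sigma=\{\gamma_1,\dots,\gamma_m\}$ on $\Sigma$, the open set $V_\sigma=\{f\in C^\infty(\Sigma):\sigma\subset\sigma(f)\}$ has the homology of a point.
\end{lm}
\begin{proof}
Call a \emph{cut} of $f$ an $m$-tuple of regular circles in the classes $\gamma_1,\dots,\gamma_m$. Let $X_q\to V_\sigma$ parametrize the ordered $(q+1)$-tuples of pairwise disjoint cuts, topologized so that the levels of the circles are locally constant. This is a local homeomorphism. Given finitely many cuts of $f$, there is another one disjoint from all of them. Hence the fibers of the semisimplicial space $X_\bullet$ over $V_\sigma$ have the homology of a point. By Convention \ref{conv}, $X_\bullet$ has the homology of $V_\sigma$.

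Now forget $f$, but remember the circles, their levels and their coorientations. This maps $X_q$ to a space $X_q'$ of labeled systems of disjoint circles. By isotopy extension the map is a fiber bundle, and its fibers are nonempty and convex.

If $h\ge2$, choose disjoint annuli $\Lambda\times S^1$ around the $\gamma_i$, with $\Lambda=\RR$. If $h=1$, then $m=1$, and we write $\Sigma=\Lambda\times S^1$ with $\Lambda=S^1$ and with $\gamma_1$ the class of the second factor. Let $X_q''\subset X_q'$ consist of the systems of circles of the form $\{\lambda\}\times S^1$. This inclusion is a weak equivalence. Indeed, the components of both spaces are given by the labels and by the linear (for $h=1$, cyclic) orders of parallel circles. Each component is contractible if $h\ge2$, and is equivalent to the circle of translations of $\Lambda$ if $h=1$ \cite{ee,gramain}.

Finally, $X_\bullet''$ is a nonempty topological flag complex in which any finite set of vertices has a common neighbor. Such a complex is weakly contractible \cite[Theorem 6.2]{grw}.
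\end{proof}

\section{Cobordisms and Jacobians}\label{sec:compare}
We now construct a filtered map from $K$ to a complex that computes the rational homotopy groups of $\cJ_\infty^*$.

\subsection{The comparison map}
For a connected commutative topological monoid $M$, let $P(M)$ be the chain complex of the simplicial vector space $\operatorname{Sing}(M)^{\rm gp}\otimes\QQ$, where ${\rm gp}$ is the degreewise group completion. Group completion does not change the classifying space of a discrete commutative monoid, and $M\simeq\Omega BM$. Hence $H_*(P(M))=\pi_*(M)\otimes\QQ$. There is a natural chain map $S_*(M)\to P(M)$, which takes pointwise products of simplices to sums.

Let $M^{(h)}\subset\cJ_\infty^*$ be the submonoid generated by $\cJ_h^*$. Thus $M^{(0)}$ is a point, and $M^{(1)}$ is the locus of products of elliptic curves. These monoids are cancellative, so the complexes $F_hP=P(M^{(h)})$ form an exhaustive filtration of $P=P(\cJ_\infty^*)$, with $F_0P=0$.

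\begin{lm}\label{lm:DT}
For $h\ge1$ the map $S_*(\cJ_h^*,\partial_h)\to\gr_hP$ is a quasi-isomorphism.
\end{lm}
\begin{proof}
The monoid $M^{(h)}$ has the quotient topology from $\bigsqcup_k(\cJ_h^*)^k$. Discarding the factors of dimension less than $h$ is therefore a continuous homomorphism to the infinite symmetric product,
$$M^{(h)}\to SP^\infty(\cJ_h^*/\partial_h).$$
It is a quasifibration with fiber $M^{(h-1)}$, by the argument of Dold and Thom \cite{dt}. Namely, over the locus of exactly $k$ factors it is a product. The pair $(\cJ_h^*,\partial_h)$ can be triangulated, so a homotopy of $\cJ_h^*$ fixing $\partial_h$ pulls a neighborhood of $\partial_h$ into $\partial_h$. This homotopy extends multiplicatively to $M^{(h)}$. On the fibers it induces translations of the connected monoid $M^{(h-1)}$, and these are homotopy equivalences.

So $\gr_hP\to P(SP^\infty(\cJ_h^*/\partial_h))$ is a quasi-isomorphism. Its composition with the map in the statement is a quasi-isomorphism by the Dold--Thom theorem.
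\end{proof}

Let $W\in D_\ba$ have positive genus, and let $\widehat W$ be obtained by capping off its boundary with discs. Consider the augmented Teichm\"uller space of $\widehat W$, that is, the space of marked stable curves \cite{hk}. In genus one we take $\HH_1\cup\mathbb P^1(\QQ)$, the augmented Teichm\"uller space of the once-punctured torus. Let $T(W)$ be the closed stratum on which all cutting circles that are essential in $\widehat W$ are pinched. It is contractible, being a product of augmented Teichm\"uller spaces, which are $\mathrm{CAT}(0)$ \cite{wolpert}. For $W$ of genus zero let $T(W)$ be a point. The complexes $S_*T(W)$ form a local system on $D_\ba$.

Let $W'$ be a component of the restriction of $W$ to $\bb\subset\ba$. There is a continuous map $T(W)\to T(W')$, written $X\mapsto X|_{W'}$, defined as follows when $W'$ has positive genus. The essential boundary circles of $W'$ correspond to nodes of $X$. Normalize these nodes, take the connected component marked by $W'$, forget the resulting punctures, and stabilize. (In genus one keep one puncture; the result does not depend on which.) These maps are compatible with further restriction. So we can form
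$$K':=\bigoplus_{p\ge0}\ \bigoplus_{a_0<\dots<a_p}C_*(D_\ba;S_*T)[p],$$
filtered by genus. The augmentation $K'\to K$ is a quasi-isomorphism on each graded piece.

Taking the Jacobian of the normalization gives a map $\jac\colon T(W)\to\cJ_\infty^*$ that does not depend on the marking. For $p=1$ we obtain a chain map
$$C_*(D_\ba;S_*T)\to C_*(D_\ba;P)\to P,$$
where the second arrow is the augmentation. Extend it by zero on the summands with $p\ne1$. The result is a filtered chain map
$$\Phi\colon K'\to P[1].$$
Indeed, the only thing to check is that for $p=2$ and $X\in T(W)$ we have $\jac(X)=\prod\jac(X|_{W'})$, where $W'$ runs over the components of $f^{-1}[a_0,a_1]$ and of $f^{-1}[a_1,a_2]$. This holds because each component of positive genus of the normalization of $X$ belongs to exactly one $X|_{W'}$.

\subsection{The graded pieces}
Fix $h\ge1$, with $\Sigma$, $G$ and $Y$ as in Section \ref{sec:cob}. Let $\hT$ be Harvey's bordification of the Teichm\"uller space of $\Sigma$ (see \cite{harer,ivanov}); for $h=1$ it is the Borel--Serre bordification of $\HH_1$. It is a contractible manifold with corners, on which the mapping class group acts properly and cocompactly. Its boundary faces $\hT_\gamma$ are indexed by the classes of essential circles. An intersection $\hT_\sigma=\bigcap_{\gamma\in\sigma}\hT_\gamma$ is contractible if $\sigma$ is a multicurve, and empty otherwise. There is an equivariant map from $\hT$ to the augmented Teichm\"uller space, sending $\hT_\sigma$ to the closed stratum where $\sigma$ is pinched.

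\begin{prop}\label{prop:graded}
Up to quasi-isomorphism, $\gr_h\Phi[-1]$ is the map
\begin{equation}\label{eq:graded}
C_*\bigl(BG;S_*(\hT,\partial\hT)\bigr)\longrightarrow S_*(\cJ_h^*,\partial_h)
\end{equation}
induced by $\jac$. For $h\ge2$ it is a quasi-isomorphism.
\end{prop}
\begin{proof}
Let $\cK'$ be the complex of sheaves on $Y$ obtained from $\cK$ by giving the generator $(\ba,W)$ coefficients in $S_*\hT_\sigma$, where $\sigma$ is the set of classes of essential cutting circles of $W$, and $\hT_\emptyset=\hT$. As in \eqref{eq:gr}, $C_*(Y;\cK')\to\gr_hK'$ is a quasi-isomorphism. Let $\cD$ be the subcomplex of sheaves of the local system $S_*\hT$ with stalks
$$\cD_f=\sum_{\gamma\in\sigma(f)}S_*\hT_\gamma.$$

For $p=1$ all cutting circles bound discs, so the coefficients are $S_*\hT$. The quotient map on these summands, extended by zero, is a chain map
\begin{equation}\label{eq:sheafmap}
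\cK'\longrightarrow(S_*\hT/\cD)[1].
\end{equation}
To check this, take a generator with $p=2$. If one of its cutting circles is essential, then its two outer faces vanish and its inner face lands in $\cD$. Otherwise exactly one outer face is nonzero, and it cancels the inner face.

The map \eqref{eq:sheafmap} is a quasi-isomorphism on stalks. If $\sigma(f)=\emptyset$, then $\cD_f=0$, and the generator in Lemma \ref{lm:stalk} goes to the class of a point of $\hT$. If $\sigma(f)\ne\emptyset$, then $\cK'_f$ is acyclic by the same lemma. In this case all intersections of the faces $\hT_\gamma$, $\gamma\in\sigma(f)$, are contractible. So $\cD_f$ has the homology of a point, and the target is acyclic as well.

Let $\cD^+$ be the local system $\sum_\gamma S_*\hT_\gamma$, summed over all $\gamma$. It is quasi-isomorphic to $S_*\partial\hT$. It has a Mayer--Vietoris resolution with one term $S_*\hT_\sigma$ for each nonempty multicurve $\sigma$. The complex $\cD$ has the same resolution, except that in each fiber of $Y\to BG$ the term for $\sigma$ is extended by zero from $V_\sigma\subset C^\infty(\Sigma)$. By Lemma \ref{lm:V}, Convention \ref{conv} and the Serre spectral sequence, $C_*(Y;\cD)\to C_*(Y;\cD^+)$ is a quasi-isomorphism.

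We have thus obtained a quasi-isomorphism
$$C_*(Y;\cK')\to C_*\bigl(BG;S_*(\hT,\partial\hT)\bigr)[1].$$
By construction, its composition with \eqref{eq:graded} and with the map of Lemma \ref{lm:DT} is the map induced by $\gr_h\Phi$. This proves the first statement.

For $h\ge2$ the components of $G$ are contractible \cite{ee}, and the mapping class group acts on $\hT$ with finite stabilizers. So the source of \eqref{eq:graded} computes the homology of the quotient of $\hT$ relative to its boundary. This is the reduced homology of the one-point compactification of $\cM_h$, which is $\cJ_h^*/\partial_h$.
\end{proof}

\subsection{The contribution of elliptic curves}
In genus one $G$ has the homotopy type of $(S^1)^2\rtimes\SL(2,\ZZ)$ \cite{ee}, and \eqref{eq:graded} is not a quasi-isomorphism. This gives the estimate that we need.

\begin{prop}\label{prop:22}
We have $\dim\bigl(\pi_{22}(\cJ_\infty^*)\otimes\QQ\bigr)\ge3$.
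\end{prop}
\begin{proof}
Let $R$ be the homotopy fiber of \eqref{eq:graded} for $h=1$, and put $L=(K'/F_0K')[-1]$. By Proposition \ref{prop:graded} there is an exact triangle $R\to L\to P\to R[1]$.

The fiber $(\mathbb{CP}^\infty)^2$ of $BG\to B\SL(2,\ZZ)$ has homology $\Sym^k\QQ^2$ in degree $2k$. So the homology of the source of \eqref{eq:graded} is computed by a spectral sequence with
$$E^2_{i,2k}=H_i^{BM}(\cA_1;\Sym^k\QQ^2)\cong H^{2-i}(\SL(2,\ZZ);\Sym^k\QQ^2),$$
and \eqref{eq:graded} is the edge map to the row $k=0$. That row is $\QQ$, placed at $i=2$. For $k>0$ only the terms with $i=1$ can be nonzero. Thus the spectral sequence degenerates, and
$$H_{22}(R)=0,\qquad H_{21}(R)\cong H^1(\SL(2,\ZZ);\Sym^{10}\QQ^2).$$
By the Eichler--Shimura isomorphism the last space has dimension $3$. One dimension comes from the Eisenstein series of weight $12$, and two come from the cusp form.

Proposition \ref{prop:K} and \eqref{eq:zero} give $H_{22}(L)\cong\QQ$, and show that $H_{21}(L)$ embeds in $H_{20}(BSO(3))\cong\QQ$. The exact sequence
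$$0\to H_{22}(L)\to H_{22}(P)\to H_{21}(R)\to H_{21}(L)$$
now yields $\dim H_{22}(P)\ge1+3-1$.
\end{proof}

\begin{rem}
The same cusp form was found in the same degree by Payne and Willwacher \cite{pw}, who showed that $H_c^{22}(\cM_9)$ has a nonzero part of weight $11$. We do not use this result.
\end{rem}

\section{Equations on the Satake compactification}\label{sec:satake}
Proposition \ref{prop:22} forces $\cU_g$ to have compactly supported cohomology in a bounded degree. This alone does not bound the number of equations, since $\cU_g$ is singular along the boundary. We therefore pass from the constant sheaf to $Rj_*\QQ$.

\begin{prop}\label{prop:nonzero}
For $g\ge44$ there is an integer $d\le23$ such that $H_c^d(\cU_g,Rj_*\QQ)\ne0$.
\end{prop}
\begin{proof}
Suppose first that $H_c^p(\cU_g)=0$ for all $p\le23$. Then $H^*(\cA_g^*)\to H^*(\cJ_g^*)$ is an isomorphism in degrees at most $22$. By Lemma \ref{lm:stable} the same holds for $H^*(\cA_\infty^*)\to H^*(\cJ_\infty^*)$. By Proposition \ref{prop:cl}(a), the space of indecomposables of $H^*(\cJ_\infty^*)$ in degree $22$ then has dimension $2$. But $\cJ_\infty^*$ is a connected $H$-space, with finite Betti numbers by Lemma \ref{lm:stable}. By the Cartan--Serre theorem this space of indecomposables is dual to $\pi_{22}(\cJ_\infty^*)\otimes\QQ$, which contradicts Proposition \ref{prop:22}.

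So the least $d$ with $H_c^d(\cU_g)\ne0$ satisfies $d\le23$. Consider the spectral sequence
$$E_2^{p,q}=H_c^p(\cU_g,R^qj_*\QQ)\ \Longrightarrow\ H_c^{p+q}(\cU_g,Rj_*\QQ).$$
The term $E_2^{d,0}$ is nonzero, and no differential leaves it. It remains to show that $E_2^{p,q}=0$ whenever $q\ge1$ and $p=d-q-1\ge0$.

Put $h=p+1$. By Lemma \ref{lm:stable}, $E_2^{p,q}=H_c^p(\cU_h,R^qj_*\QQ)$. This vanishes if $h\le3$, as $\cU_h$ is then empty. If $h\ge4$, then $q=d-h\le19$, and
$$2q+h+1=q+d+1\le43<g.$$
By Proposition \ref{prop:cl}(c), the sheaf $R^qj_*\QQ$ is constant on $\cU_h$. So $E_2^{p,q}$ is a sum of copies of $H_c^p(\cU_h)\cong H_c^p(\cU_g)$, which vanishes because $p<d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\cU_\Gamma=\cA_\Gamma^*\setminus\cJ_\Gamma^*$ is a union of $r$ affine open sets. This is the case if $r$ modular forms cut out $\cJ_\Gamma^*$, since the locus where a form of positive weight does not vanish is affine.

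Let $j_\Gamma$ be the inclusion of $\Gamma\backslash\HH_g$ in $\cA_\Gamma^*$. The variety $\Gamma\backslash\HH_g$ has only finite quotient singularities, and $Rj_{\Gamma*}$ is left $t$-exact, so $Rj_{\Gamma*}\QQ\in{}^pD^{\ge N}$. By Artin's vanishing theorem \cite[\S4.1]{bbd}, the compactly supported cohomology of this complex on any affine open set vanishes below degree $N$. All intersections of our $r$ open sets are affine. The Mayer--Vietoris spectral sequence therefore gives
$$H_c^i(\cU_\Gamma,Rj_{\Gamma*}\QQ)=0\qquad\text{for }i\le N-r.$$
The map $\cU_\Gamma\to\cU_g$ is finite, and the trace on $\Gamma\backslash\HH_g\to\cA_g$ makes $H_c^i(\cU_g,Rj_*\QQ)$ a direct summand of this group. By Proposition \ref{prop:nonzero} we get $N-r<23$, that is, $r\ge N-22$.

For the upper bound, choose forms $f_1,f_2,\dots$ in the Schottky ideal successively. By prime avoidance we can arrange that $f_i$ does not vanish identically on any irreducible component of $\{f_1=\dots=f_{i-1}=0\}\cap\cU_\Gamma$. Each step lowers the dimension of this set, so it is empty after $N+1$ steps.
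\end{proof}

\end{document}
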